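\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{geometry}
\numberwithin{equation}{section}

\title{Maximal volume entropy of compact Finsler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmnn}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\R{\mathbb{R}}
\def\ph{\varphi}
\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\Id{\mathrm{Id}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\begin{abstract}
Let $F$ be a Finsler metric, not necessarily reversible, on a compact manifold of dimension $n$, with Ricci curvature at least $-(n-1)$. We prove that its volume entropy takes the maximal value $n-1$ only if $F$ is a Riemannian hyperbolic metric. This extends the theorem of Ledrappier and Wang to Finsler geometry, with no assumption on flag curvature, $S$-curvature or conjugate points. The curvature bound is only needed on average along long minimizing geodesics. The result therefore improves the Riemannian theorem too, and covers lower bounds on the Bakry-\'Emery curvature.
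\end{abstract}

\maketitle

\section{Introduction}

In 1968, John Milnor \cite{milnor} used Bishop's inequality to control the growth of a fundamental group by Ricci curvature. For a compact manifold $M$ of dimension $n$, exponential growth is measured by the volume entropy \cite{manning}
$$h_{vol}=\lim_{r\to\infty}\frac1r\log vol(B(o,r)),$$
where the ball is taken in the universal covering $\tilde M$. Bishop's inequality gives $h_{vol}\le n-1$ whenever $\Ric\ge-(n-1)$. The case of equality was understood much later. Knieper \cite{knieper} treated negatively curved metrics, and Ledrappier and Wang removed this restriction.

\begin{thmnn}[\cite{lw}]
A compact Riemannian manifold with $\Ric\ge-(n-1)$ and $h_{vol}=n-1$ is hyperbolic.
\end{thmnn}

Liu \cite{liu} gave a second proof. The theorem now has a stable version \cite{crx}, a version for certain manifolds of finite volume \cite{bmz}, and a version for $RCD^*$ spaces \cite{cdnpsw}. All these statements assume that the metric is infinitesimally Euclidean.

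Ricci curvature and volume entropy also make sense for a Finsler metric, and we can ask whether maximal entropy forces such a metric to be hyperbolic. To our knowledge, this question has remained open. The proofs quoted above produce a Busemann function with Laplacian $n-1$ and apply Bochner's formula to it. For a Finsler metric, this approach meets three obstacles.
\begin{itemize}
\item There is no preferred volume. Once one is chosen, the comparison theorem for the Laplacian involves its $S$-curvature \cite{ohta,shen}, on which we assume nothing.
\item Bochner's formula only describes the metric in the direction of the gradient, and one direction says little about a norm.
\item Even constant curvature does not determine the local geometry. The Hilbert metric of any bounded convex domain with smooth, positively curved boundary has flag curvature $-1$ and volume entropy $n-1$ \cite{cv}.
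\end{itemize}

The closest Finsler results need much more than a Ricci bound. Akbar-Zadeh \cite{az} proved that a smooth metric of constant negative flag curvature on a compact manifold is Riemannian. The Hilbert metrics of compact strictly convex projective manifolds escape this theorem by lack of smoothness, and Crampon \cite{crampon} proved that they have entropy $n-1$ only in the hyperbolic case. The recent rigidity theorems of \cite{ggr} concern metrics without conjugate points and with constant $S$-curvature.

Our main theorem answers the question. Throughout, $M$ is connected, without boundary and of dimension $n\ge2$. Finsler metrics are smooth but need not be reversible.

\begin{thm}\label{main}
Let $F$ be a Finsler metric on a compact manifold $M$ of dimension $n$, with $\Ric\ge-(n-1)$ on unit vectors. Then
$$h_{vol}(F)\le n-1,$$
and equality holds if and only if $F$ is a Riemannian metric of constant curvature $-1$.
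\end{thm}

The pointwise bound can be weakened considerably. If $\tilde M$ is not compact, define the \emph{asymptotic Ricci curvature}
$$\rho(F)=\lim_{T\to\infty}\ \min_c\ \frac1T\int_0^T\Ric(\dot c(t))\,dt,$$
where $c:[0,T]\to\tilde M$ ranges over minimizing unit speed geodesics. The limit exists by superadditivity. We have $\rho(F)\ge\min\Ric$, and this is strict if, for instance, $\Ric$ attains its minimum only above a small ball of $M$.

\begin{thm}\label{asymptotic}
Every Finsler metric on a compact manifold of dimension $n$ with infinite fundamental group satisfies
$$h_{vol}(F)^2\le-(n-1)\,\rho(F).$$
If $h_{vol}(F)>0$, equality holds if and only if $F$ is Riemannian of constant negative curvature.
\end{thm}

As far as we know, this rigidity is new for Riemannian metrics too. It applies to the weighted Ricci curvature $\Ric_\infty$ of a smooth positive measure $m$. In the Riemannian case, with $m=e^{-V}vol$, this is the Bakry-\'Emery tensor $\Ric+\operatorname{Hess}V$. By \cite{ohta}, the bound $\Ric_\infty\ge K$ is equivalent to the curvature-dimension condition $CD(K,\infty)$.

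\begin{cor}\label{weighted}
Let $(M,F,m)$ be a compact weighted Finsler manifold of dimension $n$ with $\Ric_\infty\ge-(n-1)$. Then $h_{vol}(F)\le n-1$. Equality holds if and only if $F$ is Riemannian of curvature $-1$ and $m$ is a multiple of its volume.
\end{cor}

Our strategy comes from Crampon's article \cite{crampon}. There, entropy is bounded by Ruelle's inequality, and equality is analysed with the theorem of Ledrappier and Young, which gives smooth conditional measures on unstable manifolds. A symmetry between past and future then gives the same on stable manifolds. This uses neither a Laplacian nor a volume on $M$.

Crampon's flow is Anosov and has constant curvature from the start, while ours may have conjugate points and invariant tori. We therefore apply the argument to a measure carried by the minimizing geodesics, whose support could a priori be very thin. Equality forces the curvature to be constant on this support, and the stable and unstable manifolds then spread the support over the whole unit tangent bundle.

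We say that an invariant probability measure of the geodesic flow is \emph{without conjugate points} if almost every complete geodesic has no pair of conjugate points.

\begin{thm}\label{measure}
Let $\mu$ be an invariant probability measure without conjugate points on a compact Finsler manifold of dimension $n$. Then
$$h_\mu^2\le-(n-1)\int\Ric\,d\mu.$$
If $h_\mu>0$, equality holds if and only if $F$ is Riemannian of constant negative curvature and $\mu$ is the Liouville measure.
\end{thm}

For the Liouville measure of a Riemannian manifold without conjugate points, this is due to Freire and Ma\~n\'e \cite{fm}, whose entropy formula was carried over to Lagrangian systems by Foulon \cite{foulon}. We prove the inequality by their method. The new point is that equality for a single measure, whatever its support, determines the metric everywhere.

The same proof gives a sharper statement, closer to Crampon's. If $\Ric<0$, the ratio of two solutions of $y''+\frac{\Ric}{n-1}y=0$ identifies each geodesic with a proper interval of the projective line. The Hilbert metric of this interval defines a length element $\ell\,dt$, where $\ell$ is a positive function on the unit tangent bundle. This is the projective length used by Kobayashi \cite{kobayashi}; see section \ref{hill}.

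\begin{thm}\label{projective}
Let $F$ be a Finsler metric with $\Ric<0$ on a compact manifold of dimension $n\ge3$. Every invariant probability measure $\mu$ without conjugate points satisfies
$$h_\mu\le(n-1)\int\ell\,d\mu.$$
Equality holds for some such $\mu$ if and only if $F$ is the sum of a Riemannian norm of constant negative curvature and a closed $1$-form.
\end{thm}

Section \ref{prelim} fixes notation and states the results we borrow. Section \ref{green} expresses the Lyapunov exponents through the Riccati equation, which gives the upper bounds. Section \ref{reverse} shows that an extremal measure has full support. The equality cases of theorems \ref{measure} and \ref{projective} follow in section \ref{equality}. The last section passes to the volume entropy.

\section{Preliminaries: Finsler metrics and entropies}\label{prelim}

\subsection{Finsler manifolds}
We refer to \cite{bcs,shen} for the facts in this subsection and the next.

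A Finsler metric is a function $F:TM\to[0,\infty)$ which is positively homogeneous of degree one, positive and $C^\infty$ outside the zero section, and such that the fibrewise Hessian $g_v$ of $F^2/2$ is positive definite at every $v\ne0$. It defines a distance $d$ on $\tilde M$, possibly not symmetric. As $M$ is compact, $d$ is comparable to the lift of any Riemannian distance, and there is a minimizing geodesic from any point of $\tilde M$ to any other. A minimizing geodesic has no pair of conjugate points in its interior.

In the definition of $h_{vol}$, we use the balls $\{x:d(o,x)\le r\}$ and the lift of any smooth volume on $M$. Translating a fundamental domain by $\Gamma=\pi_1(M)$ gives
\begin{equation}\label{count}
h_{vol}(F)=\lim_{r\to\infty}\frac1r\log\#\{\gamma\in\Gamma:\ d(o,\gamma o)\le r\}.
\end{equation}

\subsection{Geodesic flow and curvature}\label{flow}
The unit tangent bundle $SM=\{F=1\}$ is compact and connected. We denote by $\pi:SM\to M$ the projection, by $\ph^t$ the geodesic flow and by $X$ its generator. The Hilbert form $A_v(Z)=g_v(v,d\pi Z)$ is a contact form with Reeb field $X$. Hence the flow preserves $\ker A$, the symplectic form $dA$ on it, and the Liouville measure, given by $A\wedge dA^{n-1}$ after normalization.

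Let $N_v\subset T_{\pi(v)}M$ be the $g_v$-orthogonal of $v$. Along each geodesic, there is a covariant derivative which preserves these spaces and their scalar products. For $Z\in\ker A_v$, the field $J(t)=d\pi(d\ph^tZ)$ satisfies the Jacobi equation
\begin{equation}\label{jacobi}
J''+R(\ph^tv)J=0.
\end{equation}
Here $R(v)$ is a symmetric endomorphism of $N_v$ which depends smoothly on $v$. The map $Z\mapsto(J(0),J'(0))$ identifies $\ker A_v$ with $N_v\oplus N_v$. Under this identification, $d\ph^tZ=(J(t),J'(t))$, and $dA$ is the standard symplectic form up to sign. We always read (\ref{jacobi}) in a parallel orthonormal frame.

The flag curvatures are the values of $g_v(R(v)w,w)$ on unit vectors $w\in N_v$, and the Ricci curvature is $\Ric(v)=\tr R(v)$. We set
$$k=\frac{\Ric}{n-1}.$$
The metric has \emph{scalar flag curvature} if $R=k\,\Id$ on $SM$. We use two known rigidity theorems, neither of which assumes reversibility.

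\begin{thm}[Akbar-Zadeh \cite{az}; see also \cite{bcs}, chapter 12]\label{akbar}
A Finsler metric of constant negative flag curvature on a compact manifold is Riemannian.
\end{thm}

\begin{thm}[Mo-Shen \cite{ms}]\label{moshen}
A Finsler metric of negative scalar flag curvature on a compact manifold of dimension $n\ge3$ is a Randers metric, that is, the sum of a Riemannian norm and a $1$-form.
\end{thm}

\subsection{Measure theoretic entropy}
Let $f$ be a smooth diffeomorphism of a compact manifold and $\nu$ an invariant probability measure. Denote by $\chi^+$ the sum of the positive Lyapunov exponents, counted with multiplicity. Ruelle's inequality \cite{ruelle} reads
\begin{equation}\label{ruelle}
h_\nu(f)\le\int\chi^+\,d\nu.
\end{equation}
It is an equality if $\nu$ is a smooth measure (Pesin \cite{pesin}). In the other direction, we have the following result.

\begin{thm}[Ledrappier-Young \cite{ly}, Theorem A and Corollary 6.1.4]\label{ly}
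Assume that $\nu$ is ergodic and that $h_\nu(f)=\int\chi^+d\nu>0$. Then the conditional measures of $\nu$ on unstable manifolds are absolutely continuous, with positive densities. In particular, for $\nu$-almost every $x$, the support of $\nu$ contains a neighbourhood of $x$ in its unstable manifold.
\end{thm}

A set $E$ is $(p,\epsilon)$-separated if any two distinct points of $E$ have images more than $\epsilon$ apart under some $f^i$, $0\le i<p$. The next statement is the main step in Misiurewicz's proof of the variational principle.

\begin{lemma}[\cite{misiurewicz}; see also \cite{kh}, section 4.5]\label{mis}
Let $p_j\to\infty$, and let $E_j$ be nonempty $(p_j,\epsilon)$-separated sets. Assume that the measures
$$\nu_j=\frac1{p_j\,\#E_j}\sum_{x\in E_j}\ \sum_{i=0}^{p_j-1}\delta_{f^ix}$$
converge weakly to $\nu$. Then $\nu$ is invariant, and $h_\nu(f)\ge\limsup_j\frac1{p_j}\log\#E_j$.
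\end{lemma}

From now on $f=\ph^1$. For a measure $\mu$ invariant under the flow, we write $h_\mu=h_\mu(f)$.

\section{Green bundles and Lyapunov exponents}\label{green}

\subsection{The Riccati equation}
The two lemmas of this subsection are classical. They go back to Green \cite{green} and Freire-Ma\~n\'e \cite{fm}; see \cite{foulon,arnaud} for Lagrangian systems. We give the proofs to show that they involve one geodesic at a time.

\begin{lemma}\label{U}
On the set of vectors $v\in SM$ whose geodesic has no conjugate points, there is a bounded measurable field $U$ of symmetric endomorphisms of $N_v$ with the following properties.
\begin{itemize}
\item Along each orbit, $U$ is differentiable and
\begin{equation}\label{riccati}
U'+U^2+R=0.
\end{equation}
\item Every solution $J$ of (\ref{jacobi}) which is bounded on $(-\infty,0]$ satisfies $J'(0)=U(v)J(0)$.
\end{itemize}
\end{lemma}

\begin{proof}
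Let $C$ and $S$ be the matrix solutions of (\ref{jacobi}) with $C(0)=S'(0)=\Id$ and $C'(0)=S(0)=0$. The matrix $S(t)$ is invertible for $t\ne0$. For $T>0$, put
$$U_T(v)=-S(-T)^{-1}C(-T).$$
Any solution is of the form $J=CJ(0)+SJ'(0)$, so that
\begin{equation}\label{boundary}
J'(0)-U_T(v)J(0)=S(-T)^{-1}J(-T).
\end{equation}
Thus the graph of $U_T(v)$ is the Lagrangian space of solutions vanishing at $-T$. It follows that $U_T(v)$ is symmetric, and that $t\mapsto U_{T+t}(\ph^tv)$ solves (\ref{riccati}) on $(-T,\infty)$.

Choose $b>0$ with $R\ge-b^2\Id$ on $SM$. For a parallel unit field $w$, the function $u(t)=\la U_{T+t}(\ph^tv)w,w\ra$ satisfies $u'\le b^2-u^2$ and is finite on $(-T,\infty)$. Comparison with the solutions of $u'=b^2-u^2$ gives
$$-b\,\Id\le U_T(v)\le b\coth(bT)\,\Id.$$
Moreover, the constancy of Wronskians gives $(S^{-1}C)'=-S^{-1}(S^{-1})^*$. Hence
$$\frac{d}{dT}U_T(v)=-S(-T)^{-1}\big(S(-T)^{-1}\big)^*.$$
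So $U_T(v)$ decreases to a limit $U(v)$ lying between $-b\,\Id$ and $b\,\Id$. Passing to the limit in the integral form of (\ref{riccati}) proves the first property.

The last formula also shows that $\int_1^\infty\|S(-T)^{-1}\|^2dT<\infty$. Thus $S(-T)^{-1}\to0$ along some sequence $T\to\infty$, and (\ref{boundary}) gives the second property.
\end{proof}

\begin{lemma}\label{traces}
If $\mu$ is an invariant probability measure without conjugate points, then
$$\int\chi^+d\mu=\int\tr U\,d\mu,\qquad \int\tr(U^2)\,d\mu=-\int\Ric\,d\mu.$$
\end{lemma}

\begin{proof}
At almost every $v$, Oseledets' theorem splits $\ker A_v$ as $E^u\oplus E^0\oplus E^s$, according to the sign of the exponents. Since $dA$ is invariant, the symplectic orthogonal of $E^u$ is $E^u\oplus E^0$.

Vectors of $E^u$ decay in the past. By lemma \ref{U}, the graph $L$ of $U(v)$ contains $E^u$. As $L$ is Lagrangian, we get
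$$E^u\subset L\subset E^u\oplus E^0.$$
The exponential growth rate of the Jacobian of $d\ph^t$ on $L$ is therefore $\chi^+(v)$. On the other hand, the Jacobi fields given by $L$ satisfy $J'=UJ$, and $U$ is bounded. So this Jacobian equals $\exp\int_0^t\tr U(\ph^sv)\,ds$ up to a bounded factor. Birkhoff's theorem gives the first formula.

For the second, (\ref{riccati}) yields
$$\tr U(\ph^1v)-\tr U(v)=-\int_0^1\big(\tr(U^2)+\Ric\big)(\ph^tv)\,dt,$$
and the left side has integral zero with respect to $\mu$.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{bound1}
An invariant probability measure $\mu$ without conjugate points satisfies $h_\mu^2\le-(n-1)\int\Ric\,d\mu$. If equality holds, then $h_\mu=\int\chi^+d\mu$, and $R=-\kappa^2\Id$ on the support of $\mu$, where $\kappa=h_\mu/(n-1)$.
\end{prop}

\begin{proof}
Put $\kappa=\frac1{n-1}\int\tr U\,d\mu$. By (\ref{ruelle}) and lemma \ref{traces}, we have $0\le h_\mu\le(n-1)\kappa$ and
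$$-\int\Ric\,d\mu=(n-1)\kappa^2+\int\tr\big((U-\kappa\Id)^2\big)\,d\mu.$$
This proves the inequality. In case of equality, $h_\mu=(n-1)\kappa=\int\chi^+d\mu$, and $U=\kappa\Id$ almost everywhere. Since $U$ is continuous along orbits, Fubini's theorem shows that $U=\kappa\Id$ along almost every complete orbit. Then (\ref{riccati}) gives $R=-\kappa^2\Id$ almost everywhere. As $R$ is continuous, this holds on the support of $\mu$.
\end{proof}

\subsection{Hilbert length along a geodesic}\label{hill}
Let $\Lambda\subset SM$ be a compact invariant set on which $k<0$, say $-b^2\le k\le-a^2$ with $0<a\le b$. Along the orbits of $\Lambda$, consider the scalar equation
\begin{equation}\label{scalar}
u'+u^2+k=0.
\end{equation}
The interval $[a,b]$ is invariant in forward time, and the difference of two solutions with values in it decreases at least like $e^{-2at}$. Hence the solution equal to $a$ at time $-T$ converges as $T\to\infty$, uniformly with respect to the orbit. The limit defines a continuous function $u_+:\Lambda\to[a,b]$ which solves (\ref{scalar}) along each orbit. Reversing time gives another continuous solution $u_-:\Lambda\to[-b,-a]$. We write
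$$u_\pm=\pm\ell+\eta.$$

The functions $y_\pm(t)=\exp\int_0^tu_\pm(\ph^sv)\,ds$ solve $y''+ky=0$. Their ratio $z=y_+/y_-$ maps $\R$ onto $(0,\infty)$, and the Hilbert metric of this interval is $dz/2z=\ell\,dt$. For $\Lambda=SM$, the function $\ell$ is thus the one in theorem \ref{projective}.

The term $\eta$ plays the role of the function with the same name in \cite{crampon}, and it also has mean zero. Indeed, (\ref{scalar}) gives $(\log\ell)'=-2\eta$. So every invariant probability measure $\mu$ on $\Lambda$ satisfies
\begin{equation}\label{eta}
\int u_+\,d\mu=\int\ell\,d\mu.
\end{equation}

\begin{prop}\label{bound2}
Assume that $\Ric<0$. An invariant probability measure $\mu$ without conjugate points satisfies $h_\mu\le(n-1)\int\ell\,d\mu$. If equality holds, then $h_\mu=\int\chi^+d\mu$, and $R=k\,\Id$ on the support of $\mu$.
\end{prop}

\begin{proof}
Put $u=\frac1{n-1}\tr U$ and $w=u-u_+$. From (\ref{riccati}) and (\ref{scalar}),
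\begin{equation}\label{w}
w'=-(w+2u_+)\,w-\frac1{n-1}\tr\big((U-u\,\Id)^2\big).
\end{equation}
Wherever $w>0$, we have $w'\le-2aw$. So if $w$ were positive at some time, it would be unbounded in the past, which is impossible. Hence $w\le0$, and by (\ref{eta}),
$$h_\mu\le\int\chi^+d\mu=(n-1)\int u\,d\mu\le(n-1)\int\ell\,d\mu.$$
In case of equality, $h_\mu=\int\chi^+d\mu$, and $w$ vanishes along almost every complete orbit. Then (\ref{w}) gives $U=u_+\Id$ along these orbits, and (\ref{riccati}) gives $R=k\,\Id$. This extends to the support by continuity.
\end{proof}

\section{Reversing the time}\label{reverse}

Propositions \ref{bound1} and \ref{bound2} give information only on the support of an extremal measure. This section shows that the support is everything.

\begin{prop}\label{support}
Let $\mu$ be an invariant probability measure with support $\Lambda$. Assume that $h_\mu=\int\chi^+d\mu$, and that $R=k\,\Id$ with $k<0$ on $\Lambda$. Then $\Lambda=SM$.
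\end{prop}

We keep these assumptions until the end of the section.

\subsection{Hyperbolicity of the support}\label{hyp}
For $v\in\Lambda$, set
$$E^u(v)=\{(w,u_+(v)w):w\in N_v\},\qquad E^s(v)=\{(w,u_-(v)w):w\in N_v\}.$$
These spaces depend continuously on $v$, and $E^u\oplus E^s=\ker A$. Since $R=k\,\Id$ on $\Lambda$, the corresponding Jacobi fields are $y_\pm(t)w$, with $w$ parallel. Both bundles are thus invariant. As $u_+\ge a$ and $u_-\le-a$, the flow uniformly expands $E^u$ and uniformly contracts $E^s$. So $\Lambda$ is a compact hyperbolic set, and
\begin{equation}\label{chi}
\int\chi^+d\mu=(n-1)\int u_+\,d\mu.
\end{equation}
None of this uses the assumption on $h_\mu$.

We apply the stable manifold theorem (\cite{kh}, sections 6.4 and 17.4). For $\epsilon>0$ small, each $v\in\Lambda$ has local strong unstable and stable manifolds $W^u_\epsilon(v)$ and $W^s_\epsilon(v)$. They are embedded discs centred at $v$, tangent there to $E^u(v)$ and $E^s(v)$, and they depend continuously on $v$. For any $\delta>0$, we have
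\begin{equation}\label{contract}
f^{-j}\big(W^u_\epsilon(v)\big)\subset W^u_\delta(f^{-j}v)\quad\text{for all large }j,
\end{equation}
and similarly for stable manifolds.

\subsection{Stable and unstable manifolds}
In \cite{crampon}, past and future are exchanged by the map $v\mapsto-v$. This map is not available for a nonreversible metric. The symmetry of the Lyapunov spectrum replaces it.

\begin{lemma}\label{saturated}
There is a nonempty compact set $\Sigma\subset\Lambda$ which contains $W^u_\epsilon(v)$ and $W^s_\epsilon(v)$ for every $v\in\Sigma$.
\end{lemma}

\begin{proof}
Decompose $\mu$ into ergodic components for $f$. Entropy and $\int\chi^+$ are both averaged in this decomposition, and each component satisfies (\ref{ruelle}). Almost every component $\nu$ is therefore carried by $\Lambda$ and satisfies $h_\nu(f)=\int\chi^+d\nu$. This number is positive, since $\Lambda$ is hyperbolic. Fix such a $\nu$, and let $\Sigma$ be its support. It is invariant under $f$.

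For $0<\delta\le\epsilon$, consider the closed set
$$\Sigma_\delta=\{v\in\Sigma:\ W^u_\delta(v)\subset\Sigma\}.$$
By theorem \ref{ly}, we have $\nu(\Sigma_\delta)>0$ for some $\delta$. By ergodicity, almost every $v$ satisfies $f^{-j}v\in\Sigma_\delta$ for arbitrarily large $j$. Then (\ref{contract}) gives $W^u_\epsilon(v)\subset f^j(\Sigma)=\Sigma$. So the closed set $\Sigma_\epsilon$ has full measure, and it equals $\Sigma$.

Since $f$ preserves a volume, the sum of all Lyapunov exponents of $\nu$ is zero. The sum of the positive exponents is thus the same for $f$ and for $f^{-1}$. We also have $h_\nu(f^{-1})=h_\nu(f)$. Hence the same measure $\nu$ satisfies the assumption of theorem \ref{ly} for $f^{-1}$. The preceding argument, applied to $f^{-1}$, gives $W^s_\epsilon(v)\subset\Sigma$ for all $v\in\Sigma$.
\end{proof}

\subsection{Propagation along the contact distribution}

\begin{proof}[Proof of proposition \ref{support}]
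Let $\Sigma$ be given by lemma \ref{saturated}, and let $Y$ be a smooth section of $\ker A$ over $SM$. We show that the flow of $Y$ preserves $\Sigma$, by an argument of Bony \cite{bony}.

Fix a Riemannian metric on $SM$. Let $c$ be an integral curve of $Y$ with $c(0)\in\Sigma$, and let $\delta(t)$ be the distance from $c(t)$ to $\Sigma$. The function $\delta$ is Lipschitz. Suppose that $\delta(t)>0$. Choose a point $v\in\Sigma$ closest to $c(t)$, and a minimizing unit speed geodesic $\sigma:[0,\delta(t)]\to SM$ from $v$ to $c(t)$.

The discs $W^u_\epsilon(v)$ and $W^s_\epsilon(v)$ lie in $\Sigma$, so $\dot\sigma(0)$ is orthogonal to both. It is therefore orthogonal to $E^u(v)\oplus E^s(v)=\ker A_v$, and in particular to $Y(v)$. By the first variation formula, the upper right derivative of $\delta$ at $t$ is at most
$$\la Y(c(t)),\dot\sigma(\delta(t))\ra=\int_0^{\delta(t)}\la\nabla_{\dot\sigma}Y,\dot\sigma\ra\,ds\le\|\nabla Y\|_\infty\,\delta(t).$$
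As $\delta(0)=0$, Gronwall's lemma gives $\delta(t)=0$ for all $t\ge0$. The same applies to $-Y$.

Since $A$ is a contact form, the sections of $\ker A$ and their brackets span every tangent space. By the Chow-Rashevskii theorem, any two points of the connected manifold $SM$ are joined by a finite chain of integral curves of such sections. Hence $\Sigma=SM$, and so $\Lambda=SM$.
\end{proof}

\section{The equality cases}\label{equality}

\subsection{Constant flag curvature}

\begin{proof}[Proof of theorem \ref{measure}]
The inequality is in proposition \ref{bound1}. Assume that equality holds with $h_\mu>0$. By the same proposition, $h_\mu=\int\chi^+d\mu$, and $R=-\kappa^2\Id$ on the support of $\mu$, with $\kappa=h_\mu/(n-1)>0$. By proposition \ref{support}, this support is $SM$. So $F$ has constant flag curvature $-\kappa^2$, and it is Riemannian by theorem \ref{akbar}.

The geodesic flow of such a metric has topological entropy $(n-1)\kappa$, and its unique measure of maximal entropy is the Liouville measure (see \cite{kh}, chapter 20). This identifies $\mu$ and also proves the converse.
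\end{proof}

\subsection{Scalar flag curvature}
For theorem \ref{projective}, we need to know which Randers metrics can occur in theorem \ref{moshen}.

We first recall some facts on sprays \cite{shen}. A spray is an equation $\ddot x^i+2G^i(x,\dot x)=0$, where $G(x,y)$ is positively homogeneous of degree two in $y$. Its curvature in the direction $y$ is the endomorphism $R_y$ of $T_xM$ with matrix
\begin{equation}\label{berwald}
R^i_l=2\frac{\partial G^i}{\partial x^l}-y^j\frac{\partial^2G^i}{\partial x^j\partial y^l}+2G^j\frac{\partial^2G^i}{\partial y^j\partial y^l}-\frac{\partial G^i}{\partial y^j}\frac{\partial G^j}{\partial y^l}.
\end{equation}
It vanishes on $y$, so it acts on $T_xM/\R y$. For the spray of a Finsler metric and a unit vector $y$, this action is that of $R(y)$ on $N_y$. If two sprays have the same oriented geodesics up to parametrization, their actions on $T_xM/\R y$ differ by a multiple of the identity.

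\begin{prop}\label{randers}
Let $F$ be a Finsler metric of negative scalar flag curvature on a compact manifold of dimension $n\ge3$. Then $F=\alpha+\beta$, where $\alpha$ is a Riemannian norm of constant negative curvature and $\beta$ is a closed $1$-form.
\end{prop}

\begin{proof}
By section \ref{hyp}, the geodesic flow is Anosov. It preserves a volume, so it has a dense orbit \cite{anosov}. By theorem \ref{moshen}, we can write $F=\alpha+\beta$ with $\alpha$ Riemannian and $\beta$ a $1$-form. In this proof, scalar products, norms and $\nabla$ refer to $\alpha$.

Define a skew-symmetric endomorphism $B$ by $\la Bv,w\ra=-d\beta(v,w)$. By the Euler-Lagrange equation, the geodesics of $F$ are, up to parametrization, the solutions of
\begin{equation}\label{magnetic}
\nabla_{\dot x}\dot x=|\dot x|\,B\dot x.
\end{equation}
This is the spray $G=G_\alpha+Q$, where $G_\alpha$ is the spray of $\alpha$ and $Q(x,y)=-\frac12|y|By$. Its curvature $R_y$ acts on $T_xM/\R y$ as a scalar. So, for $|y|=1$, the number $\la R_yw,w\ra$ does not depend on the unit vector $w\perp y$.

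\smallskip
\emph{The derivative of $B$.} Compute (\ref{berwald}) in normal coordinates for $\alpha$ at $x$. We get the curvature of $\alpha$, two terms quadratic in $Q$, and two terms linear in $Q$. Since $Q$ is odd in $y$, the linear terms are odd in $y$ and all the others are even. For $|y|=1$ and $w\perp y$, the linear terms send $w$ to
$$-(\nabla_wB)y+\tfrac12(\nabla_yB)w.$$
As $\nabla_yB$ is skew-symmetric, we obtain
$$\la R_yw,w\ra-\la R_{-y}w,w\ra=2\la(\nabla_wB)w,y\ra.$$
The right side is thus independent of the unit vector $w\perp y$. Averaging over an orthonormal basis of $y^\perp$ shows that
$$\la(\nabla_wB)w,y\ra=\la\xi,y\ra,\qquad\text{where }\ \xi=\frac1{n-1}\sum_{i=1}^n(\nabla_{e_i}B)e_i$$
and $(e_i)$ is any orthonormal basis of $T_xM$. Hence $(\nabla_wB)w=|w|^2\xi-\la\xi,w\ra w$ for all $w$.

It follows that the tensor
$$\la(\nabla_uB)v,w\ra-\la u,v\ra\la\xi,w\ra+\la u,w\ra\la\xi,v\ra$$
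vanishes for $u=v$. It is skew-symmetric in $(v,w)$, so it is a $3$-form. Its cyclic sum is zero because $d\beta$ is closed. It therefore vanishes:
\begin{equation}\label{nablaB}
(\nabla_uB)v=\la u,v\ra\xi-\la\xi,v\ra u.
\end{equation}

\smallskip
\emph{A first integral.} Put $\|B\|^2=\sum_i|Be_i|^2$. Along a solution of (\ref{magnetic}) with velocity $v$ of norm $1$, equation (\ref{nablaB}) gives
$$\frac d{dt}|Bv|^2=2\la(\nabla_vB)v+B^2v,Bv\ra=2\la\xi,Bv\ra,$$
$$\frac12\frac d{dt}\|B\|^2=\la\xi,Bv\ra-\la v,B\xi\ra=2\la\xi,Bv\ra.$$
So $|Bv|^2-\frac12\|B\|^2$ is a first integral on the unit tangent bundle of $\alpha$. Since there is a dense orbit, it is constant.

In particular, $|Bv|^2=\lambda(x)$ depends only on the base point. Then $\|B\|^2=n\lambda$, and $(1-\frac n2)\lambda$ is constant. As $n\ge3$, the function $\lambda$ is constant. If it were positive, $d\beta$ would be an exact symplectic form on a compact manifold, which Stokes' theorem forbids. Hence $B=0$, and $\beta$ is closed.

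\smallskip
\emph{The curvature of $\alpha$.} Now (\ref{magnetic}) is the geodesic equation of $\alpha$. So two planes of $T_xM$ which share a line have the same sectional curvature. All planes of $T_xM$ then have the same curvature, and Schur's lemma shows that it is constant on $M$. The geodesic flow of a compact flat or spherical space form has no dense orbit, so this constant is negative.
\end{proof}

\begin{proof}[Proof of theorem \ref{projective}]
The inequality is in proposition \ref{bound2}. If equality holds for some $\mu$, propositions \ref{bound2} and \ref{support} give $R=k\,\Id$ on $SM$, and proposition \ref{randers} applies.

Conversely, let $F=\alpha+\beta$ be of the stated form. It has the same geodesics as $\alpha$, so its flag curvature is scalar. This curvature is negative because $\Ric<0$, so there are no conjugate points. For the Liouville measure $\mu$, Pesin's formula, (\ref{chi}) and (\ref{eta}) give $h_\mu=(n-1)\int\ell\,d\mu$.
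\end{proof}

The last argument shows that equality holds for the Liouville measure of every negatively curved surface. The assumption $n\ge3$ is thus necessary in theorem \ref{projective}.

\section{Volume entropy and minimizing geodesics}\label{volume}

Let $\mathcal M_T\subset SM$ be the set of vectors whose geodesic, lifted to $\tilde M$, is minimizing on $[-T,T]$. It is closed. The set $\mathcal M=\bigcap_{T>0}\mathcal M_T$ is compact and invariant, and its geodesics have no conjugate points.

It remains to find a measure of large entropy on $\mathcal M$. For Riemannian metrics, this refinement of Manning's inequality \cite{manning} can be found in \cite{kh}, section 9.6, and in \cite{gkos}. We check that it does not depend on the metric being Riemannian or reversible.

\begin{prop}\label{minimal}
If $\Gamma$ is infinite, there is an invariant probability measure $\mu$ carried by $\mathcal M$ with $h_\mu\ge h_{vol}(F)$.
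\end{prop}

\begin{proof}
Let $\Gamma_p=\{\gamma\in\Gamma:\ p\le d(o,\gamma o)<p+1\}$. By (\ref{count}), there are integers $p_j\to\infty$ such that $\Gamma_{p_j}$ is nonempty and
$$\frac1{p_j}\log\#\Gamma_{p_j}\longrightarrow h_{vol}(F).$$
For each $\gamma\ne1$, choose a minimizing unit speed geodesic $c_\gamma$ from $o$ to $\gamma o$. Let $v_\gamma\in SM$ be the projection of its initial vector.

Fix a Riemannian metric on $M$, a number $\epsilon_0>0$ smaller than its injectivity radius, and a Riemannian metric on $SM$. Choose $\epsilon>0$ such that, whenever $v$ and $w$ are $\epsilon$-close, the points $\pi(\ph^tv)$ and $\pi(\ph^tw)$ are $\epsilon_0$-close for all $t\in[0,1]$.

Let $\gamma,\gamma'\in\Gamma_p$, and assume that $f^iv_\gamma$ and $f^iv_{\gamma'}$ are $\epsilon$-close for $0\le i<p$. The two geodesics of $M$ then stay $\epsilon_0$-close on $[0,p]$. Their lifts $c_\gamma$ and $c_{\gamma'}$ start at the same point, so by continuity they also stay $\epsilon_0$-close on $[0,p]$. Hence the distance from $\gamma o$ to $\gamma'o$ is bounded independently of $p$. For a given $\gamma$, this leaves at most $K$ possibilities for $\gamma'$, where $K$ depends neither on $\gamma$ nor on $p$.

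The set $\{v_\gamma:\gamma\in\Gamma_{p_j}\}$ therefore contains a $(p_j,\epsilon)$-separated subset $E_j$ with $\#E_j\ge\#\Gamma_{p_j}/K$. After passing to a subsequence, the measures $\nu_j$ of lemma \ref{mis} converge to an $f$-invariant measure $\nu$ with $h_\nu(f)\ge h_{vol}(F)$.

For $v\in E_j$ and $T\le i\le p_j-T$, we have $f^iv\in\mathcal M_T$. Thus $\nu_j(\mathcal M_T)\to1$. Since $\mathcal M_T$ is closed, $\nu(\mathcal M_T)=1$ for every $T$, and so $\nu(\mathcal M)=1$. The measure $\mu=\int_0^1\ph^t_*\nu\,dt$ is invariant under the flow, is carried by $\mathcal M$, and has entropy $h_\nu(f)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{asymptotic}]
Let $\mu$ be given by proposition \ref{minimal}. By invariance,
$$\int\Ric\,d\mu=\int\Big(\frac1T\int_0^T\Ric(\ph^tv)\,dt\Big)d\mu(v)$$
for every $T>0$. Since $\mu$ is carried by $\mathcal M$, letting $T\to\infty$ gives $\int\Ric\,d\mu\ge\rho(F)$. By theorem \ref{measure},
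$$h_{vol}(F)^2\le h_\mu^2\le-(n-1)\int\Ric\,d\mu\le-(n-1)\rho(F).$$
If the extreme terms are equal and positive, then $\mu$ realizes equality in theorem \ref{measure} with $h_\mu>0$. So $F$ is Riemannian of constant negative curvature. Conversely, in curvature $-\kappa^2$ we have $h_{vol}=(n-1)\kappa$ and $\rho=-(n-1)\kappa^2$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main} and corollary \ref{weighted}]
By definition \cite{ohta}, $\Ric_\infty=\Ric+X\psi$, where $\psi$ is the $S$-curvature of $m$, a smooth function on $SM$. Taking $\psi=0$ in the case of theorem \ref{main}, we have in both cases
$$\Ric+X\psi\ge-(n-1).$$
If $\Gamma$ is finite, then $h_{vol}(F)=0$ and there is nothing to prove. Otherwise, the integral of $X\psi$ along any orbit segment is bounded by $2\max|\psi|$, so $\rho(F)\ge-(n-1)$. Theorem \ref{asymptotic} gives $h_{vol}(F)\le n-1$.

If $h_{vol}(F)=n-1$, then equality holds in theorem \ref{asymptotic}. So $F$ is Riemannian of constant negative curvature, and the value of the entropy shows that this curvature is $-1$. The converse is clear. This proves theorem \ref{main}.

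In the equality case of the corollary, write $m=e^{-V}vol$. We now know that $\Ric=-(n-1)$, so the assumption becomes $\operatorname{Hess}V\ge0$. Since $M$ is compact, $V$ is constant.
\end{proof}

\end{document}
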